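# Global weak solutions of the quantum Euler equations with vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the inviscid quantum hydrodynamic system on $\mathbb R^2$ and $\mathbb T^2$ for rotational data of any size with finite mass, energy and potential enstrophy. Vacuum is allowed. The solutions satisfy the energy inequality, the vorticity equation and the convex Casimir inequalities. If the potential vorticity is bounded, they conserve energy at every time and are continuous in the energy space. We also construct global axisymmetric rotational solutions in $\mathbb R^3$. The proof extends the polar factorization method of Antonelli and Marcati to a Schrödinger equation whose gauge field is transported by the fluid.

## 1. Introduction

The quantum Euler system is

$$\partial_t\rho+\operatorname{div}J=0,\qquad \partial_tJ+\operatorname{div}\frac{J\otimes J}{\rho}+\nabla\rho^\gamma=\frac12\rho\nabla\frac{\Delta\sqrt\rho}{\sqrt\rho}.$$

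Following [1, 2], a *state* is a pair $(\sqrt\rho,\Lambda)\in H^1\times L^2$ with $\Lambda=0$ a.e. on $\{\rho=0\}$. Its current is $J=\sqrt\rho\,\Lambda$ and its energy is

$$\mathcal E=\int \tfrac12|\nabla\sqrt\rho|^2+\tfrac12|\Lambda|^2+f(\rho),\qquad f(\rho)=\frac{\rho^\gamma}{\gamma-1}.$$

A *global weak solution* is a bounded measurable family of states, indexed by $t\ge0$, such that $(\rho,J)$ is continuous in $t$ with values in $\mathcal D'$ and, in distributions,

$$\partial_t\rho+\operatorname{div}J=0,\qquad \partial_tJ+\operatorname{div}\big(\Lambda\otimes\Lambda+\nabla\sqrt\rho\otimes\nabla\sqrt\rho\big)+\nabla\rho^\gamma=\tfrac14\nabla\Delta\rho. \tag{1.1}$$

In two dimensions, a state has *potential vorticity* $q$ if

$$\operatorname{curl}J-2\nabla\sqrt\rho\wedge\Lambda=\rho^2q. \tag{1.2}$$

For a smooth flow $J=\rho u$ with $\rho>0$, this says $q=\operatorname{curl}u/\rho$. The *potential enstrophy* is $\int\rho q^2$.

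### Known results

**Irrotational flows.** Antonelli and Marcati [1, 2] obtained global finite energy weak solutions for data generated by an $H^1$ wave function. Antonelli, Marcati and Zheng [3] treated hydrodynamic data with quantized point vortices or radial symmetry, and Yu [20] treated the isothermal pressure. In all these works the left side of (1.2) vanishes.

**Smooth rotational flows.** Benzoni-Gavage, Danchin and Descombes [6] proved local well-posedness away from vacuum. For small perturbations of a constant state in dimension at least three, Audiard [4] bounded the lifespan from below by the inverse size of the rotational part; see also Sun [18].

**Convex integration.** For a class of Euler–Korteweg systems including the quantum case, Donatelli, Feireisl and Marcati [11] constructed infinitely many weak solutions for all sufficiently smooth periodic data. Their energy may jump upward at $t=0$, and solutions obeying the energy inequality are obtained only for specially constructed data. For the incompressible Euler equations, Demmel and Wiedemann [9] recently obtained the energy inequality for every $L^2$ datum. These constructions give no control of the vorticity.

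**Constant potential vorticity.** It is known formally that the rotational part of the velocity acts as a magnetic potential; see Nottale [17]. When $q$ is constant and $\gamma=2$, system (1.5) below is the defocusing Chern–Simons–Schrödinger system of Jackiw and Pi [13]. Its Cauchy problem was studied by Bergé, de Bouard and Saut [7], and Lim [15] proved global well-posedness in $H^1(\mathbb R^2)$.

To my knowledge, global existence of weak solutions satisfying the energy inequality was open for general rotational data, even for smooth positive data on $\mathbb T^2$.

### New results

**Theorem 1.** *Let $X=\mathbb R^2$ or $\mathbb T^2$, and let $\gamma>1$. Let $\sqrt{\rho_0}\in H^1(X)$ and $\int\rho_0q_0^2<\infty$. Assume either*

- **(a)** *$J_0=\rho_0u_0$, where $u_0\in L^1_{loc}$, $\int\rho_0|u_0|^2<\infty$ and $\operatorname{curl}u_0=\rho_0q_0$; or, more generally,*
- **(b)** *$\rho_0=|\psi_0|^2$ and $J_0=\operatorname{Im}(\bar\psi_0\nabla\psi_0)+\rho_0A_0$, where $\psi_0\in H^1$, and $A_0\in L^6$ is a real vector field with $\operatorname{div}A_0=0$ and $\operatorname{curl}A_0=\rho_0q_0$.*

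*Then there is a global weak solution with data $(\rho_0,J_0)$ such that:*

1. *Mass is conserved, and $\mathcal E(t)\le\mathcal E(0)$ for every $t\ge0$.*
2. *At every time the state has a potential vorticity $q(t)$. The vorticity $\rho q$ is continuous in $t$ with values in $\mathcal D'$, equals $\rho_0q_0$ at $t=0$, and solves*
$$\partial_t(\rho q)+\operatorname{div}(qJ)=0. \tag{1.3}$$
*For every $t\geq 0$ and every convex $\Phi:\mathbb R\to[0,\infty)$ with $\Phi(0)=0$,*
$$\int\rho(t)\Phi(q(t))\le\int\rho_0\Phi(q_0). \tag{1.4}$$
3. *If $q_0\in L^\infty$, then $\mathcal E(t)=\mathcal E(0)$ for every $t\geq 0$, and $(\sqrt\rho,\Lambda)\in C([0,\infty);H^1\times L^2)$.*

In particular, every smooth datum on $\mathbb T^2$ with $\rho_0>0$ has a global energy-conserving weak solution. On $\mathbb R^2$, case (b) allows any $\psi_0\in H^1$ and any $q_0\in L^2(\rho_0\,dx)$, so quantized vortices and distributed vorticity may coexist. The choice $q_0=0$ gives the wave function data of [2].

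In $\mathbb R^3$ put $\xi=(-x_2,x_1,0)$ and $r=|\xi|$. A function or vector field is *axisymmetric* if it is invariant under rotations about the $x_3$-axis.

**Theorem 2.** *Let $1<\gamma\le2$. Let $\rho_0,q_0$ be axisymmetric, with $\sqrt{\rho_0}\in H^1(\mathbb R^3)$, $q_0\in L^\infty$ and $\int r^2\rho_0q_0^2<\infty$. Assume (a) or (b) with axisymmetric $u_0$ or $(\psi_0,A_0)$, with curl equal to $\rho_0q_0\xi$, and with $L^3$ in place of $L^6$.*

*Then there is a global axisymmetric weak solution with these data that satisfies conclusion 1 of Theorem 1. Moreover, there is a bounded $q$ satisfying (1.4) such that*
$$\operatorname{curl}J-2\nabla\sqrt\rho\times\Lambda=\rho^2q\,\xi,\qquad \partial_t(\rho q\,\xi)+\operatorname{curl}(q\,\xi\times J)=0.$$

These theorems are compressible counterparts of the existence results of Yudovich [21], DiPerna–Majda [10] and Ukhovskii–Yudovich [19] for incompressible flow. Uniqueness is not claimed; with vacuum it can fail even for irrotational solutions [16]. General three-dimensional data are not treated.

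### Method

The key idea of [2] is to read the state off an $H^1$ wave function through its polar factor, without defining a velocity in the vacuum. We apply it to the covariant derivative $D=\nabla+iA$.

Write $a^\perp=(-a_2,a_1)$, $h=f'$, $\rho=|\psi|^2$ and $J=\operatorname{Im}(\bar\psi D\psi)$. We solve

$$\begin{gathered}i\partial_t\psi=-\tfrac12D^2\psi+(V+h(\rho))\psi,\qquad\operatorname{div}A=0,\\ B:=\operatorname{curl}A=\rho q,\qquad E:=\partial_tA-\nabla V=-qJ^\perp .\end{gathered} \tag{1.5}$$

The Lorentz force $\rho E+BJ^\perp$ vanishes, so $(\rho,J)$ formally solves (1.1).

The main difficulty is the product $qJ$, since both factors converge only weakly along approximations. The local smoothing used in [2] is unavailable on the torus. We prove instead that the Lorentz force is weakly continuous (Lemma 6.2). We then show that the momentum identity holds at the low regularity of the limit (Lemma 6.4).

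**Notation.** We write $\|\cdot\|_p$ for the spatial $L^p$ norm, $L^a_TZ=L^a(0,T;Z)$, and $H^{s,p}$ for Bessel potential spaces. The pairing $\langle a,b\rangle$ extends $\int a\cdot\bar b$. The Leray projection is $\mathbb P=1-\nabla\Delta^{-1}\operatorname{div}$. Repeated indices are summed. The mollifier $\eta_\delta$ is smooth, radial, nonnegative and supported in $\{|x|\le\delta\}$. Sections 2–7 prove Theorem 1.

## 2. Polar factorization with a gauge field

For $\psi\in H^1$, let $\phi=\psi/|\psi|$ where $\psi\ne0$, and $\phi=0$ elsewhere. Recall that $\nabla\psi=0$ a.e. on $\{\psi=0\}$. By [2, Lemma 3.1], $\nabla|\psi|=\operatorname{Re}(\bar\phi\nabla\psi)$, and $\psi\mapsto\bar\phi\nabla\psi$ is continuous from $H^1$ to $L^2$.

**Lemma 2.1.** *Let $\psi\in H^1$, $A\in L^3_{loc}$, $A\psi\in L^2$ and $\operatorname{curl}A\in L^{3/2}$. Put $\sqrt\rho=|\psi|$ and $\Lambda=\operatorname{Im}(\bar\phi D\psi)$. Then $(\sqrt\rho,\Lambda)$ is a state with $J=\operatorname{Im}(\bar\psi D\psi)$, and*
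$$\operatorname{Re}(\overline{D\psi}\otimes D\psi)=\nabla\sqrt\rho\otimes\nabla\sqrt\rho+\Lambda\otimes\Lambda,$$
$$\operatorname{curl}J-2\nabla\sqrt\rho\wedge\Lambda=\rho\operatorname{curl}A.$$

*Proof.* Almost everywhere, including on the vacuum, $D\psi=\phi(\nabla\sqrt\rho+i\Lambda)$. This gives the first identity. The second is the sum of
$$\operatorname{curl}\operatorname{Im}(\bar\psi\nabla\psi)=\operatorname{Im}(\nabla\bar\psi\wedge\nabla\psi)=2\nabla\sqrt\rho\wedge(\Lambda-\sqrt\rho A)$$
and $\operatorname{curl}(\rho A)=2\sqrt\rho\,\nabla\sqrt\rho\wedge A+\rho\operatorname{curl}A$. ∎

**Case (a) is contained in case (b).** By Hölder's inequality, $\rho_0q_0\in L^1\cap L^{3/2}$. Let $A_0\in L^6$ be its Biot–Savart field; on $\mathbb T^2$, give $A_0$ the same mean as $u_0$. Then $u_0-A_0=\nabla S$ with $S\in W^{1,1}_{loc}(X)$. The function $\psi_0=\sqrt{\rho_0}e^{iS}$ is locally absolutely continuous on almost every coordinate line, and
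$$\nabla\psi_0=e^{iS}\big(\nabla\sqrt{\rho_0}+i\sqrt{\rho_0}(u_0-A_0)\big)\in L^2.$$
So (b) holds. We assume (b) from now on.

## 3. A conservative regularization

Fix a small $\varepsilon>0$ and write $\eta=\eta_\varepsilon$. The unknowns are $(\psi,A,\mu)$. With $\rho=|\psi|^2$ and $J=\operatorname{Im}(\bar\psi D\psi)$, define

$$\sigma=\eta*\rho+\varepsilon,\qquad v=\frac{\eta*J}{\sigma},\qquad U=\eta*h(\sigma),$$
$$E=-\eta*(\mu v^\perp),\qquad V=-\Delta^{-1}\operatorname{div}E.$$

Thus $v$ is a density-weighted (Favre) average of the velocity. We solve

$$i\partial_t\psi=-\tfrac12D^2\psi+(V+U)\psi,\qquad\partial_tA=\mathbb PE,\qquad\partial_t\mu+\operatorname{div}(\mu v)=0, \tag{3.1}$$

with $\psi(0)=\psi_0$, $A(0)=\eta*\eta*A_0$ and $\mu(0)=\eta*(\rho_0q_0)$. Note that $\partial_tA-\nabla V=E$ and $\operatorname{div}A=0$.

We use the standard linear theory for smooth coefficients. Suppose that $A$, $\partial_tA$ and $W$ are real and belong to $C([0,T];C_b^k)$ for all $k$, and that $\operatorname{div}A=0$. Then $i\partial_t\psi=-\frac12D^2\psi+W\psi$ is well posed in $H^1$ and unitary in $L^2$. Moreover $\|\psi(t)\|_{H^1}\le e^{Ct}\|\psi(0)\|_{H^1}$, with $C$ controlled by the $C^1_b$ norms of $A$ and $W$, and

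$$\partial_t\rho+\operatorname{div}J=0,\qquad\frac d{dt}\frac12\|D\psi\|_2^2=\int J\cdot(\partial_tA-\nabla W). \tag{3.2}$$

These facts follow from the energy method for smooth data, since $A\cdot\nabla$ is skew-symmetric, and extend to $H^1$ by density.

**Proposition 3.1.** *System (3.1) has a global solution with $\psi\in C([0,\infty);H^1)$ and with $A,V$ smooth in $x$. It satisfies $\operatorname{curl}A=\eta*\mu$. It conserves mass and*
$$\mathcal E_\varepsilon=\tfrac12\|D\psi\|_2^2+\int\big(f(\sigma)-f(\varepsilon)\big),$$
*and $\limsup_{\varepsilon\to0}\mathcal E_\varepsilon\le\mathcal E(0)$. With $q=\mu/\sigma$ and $\Phi$ as in (1.4),*
$$\int\sigma(t)\Phi(q(t))\le\int\rho_0\Phi(q_0). \tag{3.3}$$

*Proof. Local existence.* Consider pairs $(s,j)$ in the ball of radius $M$ of $C([0,T];C_b^1)$, with $s\ge0$ and $T\le1$. Use them in place of $(\eta*\rho,\eta*J)$ to define $\sigma$, $v$ and $U$. Let $\Xi_t$ be the flow of $v$, and let $\mu(t)$ be the push-forward of $\mu(0)$. Then
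$$E(t,x)=-\int\eta(x-\Xi_t(y))\,v^\perp(t,\Xi_t(y))\,\mu(0,y)\,dy.$$
By Gronwall's lemma, $(s,j)\mapsto E$ is bounded and Lipschitz into $C([0,T];W^{k,1})$ for every $k$. The Fourier transform shows that $\mathbb P$ and $\Delta^{-1}\operatorname{div}$ map $W^{k+4,1}$ to $C_b^k$. Hence $\partial_tA$, $V$ and $U$ are bounded and Lipschitz functions of $(s,j)$ in $C([0,T];C_b^k)$.

Solve the linear equation for $\psi$, and map $(s,j)$ to $(\eta*\rho,\eta*J)$. The image has norm at most $C_\varepsilon\sup_t\|\psi\|_{H^1}^2(1+\|A\|_\infty)$. So the set of pairs is preserved if we choose first $M$ large and then $T$ small.

For two inputs, the $L^2$ estimate for the difference gives
$$\sup_t\big(\|\psi_1-\psi_2\|_2+\|A_1-A_2\|_\infty\big)\le CT\|(s_1,j_1)-(s_2,j_2)\|.$$
The left side controls the difference of the outputs. Indeed, with $w=\psi_1-\psi_2$, the only term containing $\nabla w$ is
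$$\eta*(\bar\psi_2\nabla w)=\nabla\eta*(\bar\psi_2w)-\eta*(w\nabla\bar\psi_2).$$
Thus the map is a contraction for a time depending only on $\varepsilon$ and on bounds for $\|\psi(0)\|_{H^1}$, $\|A(0)\|_{C_b^1}$ and $\|\mu(0)\|_1$.

*Conservation laws.* We have $\partial_t\operatorname{curl}A=\operatorname{curl}E=-\eta*\operatorname{div}(\mu v)$, so $\operatorname{curl}A=\eta*\mu$. By (3.2), $\partial_t\sigma+\operatorname{div}(\sigma v)=0$. The second term of $\mathcal E_\varepsilon$ therefore has derivative $\int J\cdot\nabla U$, and
$$\frac d{dt}\mathcal E_\varepsilon=\int J\cdot E=-\int\sigma v\cdot\mu v^\perp=0.$$

Both $\sigma$ and $\mu$ are pushed forward by $\Xi_t$. So $q$ is constant along the flow and $\int\sigma\Phi(q)$ is conserved. At $t=0$, Jensen's inequality gives
$$\sigma\Phi(\mu/\sigma)\le\eta*(\rho_0\Phi(q_0))+\varepsilon\Phi(0).$$
This proves (3.3).

Also by Jensen's inequality, $\int(f(\sigma(0))-f(\varepsilon))\le\int(f(\rho_0+\varepsilon)-f(\varepsilon))$. The right side tends to $\int f(\rho_0)$ by dominated convergence. Since $A(0)\to A_0$ in $L^6$, we obtain $\limsup\mathcal E_\varepsilon\le\mathcal E(0)$.

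*Continuation.* Mass and energy bound $\|J\|_1$, hence $\|v\|_\infty$. The norm $\|\mu\|_1$ is constant. So $E$ stays bounded in each $W^{k,1}$, and $\|A\|_{C^1_b}$ grows at most linearly. So does $\|\nabla\psi\|_2\le\|D\psi\|_2+\|A\|_\infty\|\psi\|_2$. The solution is therefore global. ∎

## 4. Uniform bounds

Put $Y=H^{2/3,4}(X)$, so that $Y^*=H^{-2/3,4/3}$. The space $Y$ is an algebra and embeds in $C_b^{1/6}$. Hence $L^1\subset Y^*$. The projection $\mathbb P$ is bounded on $Y^*$.

Let $P_N$, $N=1,2,4,\dots$, be inhomogeneous Littlewood–Paley projections. We use

$$\|e^{it\Delta/2}P_Ng\|_{L^4([0,1/N]\times X)}\le C\|P_Ng\|_2. \tag{4.1}$$

On $\mathbb R^2$ this is the classical Strichartz inequality. On $\mathbb T^2$ it is the semiclassical estimate of Burq, Gérard and Tzvetkov [8]. The device of summing such estimates over short intervals comes from [8, 14].

**Lemma 4.1.** *For each $T$, the following are bounded uniformly in $\varepsilon$:*

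1. *$\psi$ in $L^\infty_TH^1$, and in $L^4_TH^{s,4}$ for $s<3/4$; $\partial_t\psi$ in $L_T^\infty H^{-1}$.*
2. *$\mu$ and $\nabla A$ in $L^4_TL^2$, and in $L^\infty_TL^p$ for $1<p<2$; $A$ in $L^\infty_TL^m$ for $2<m<\infty$.*
3. *$\mu v$ and $E$ in $L^\infty_TL^1$; $\partial_tA$ and $\nabla V$ in $L^\infty_TY^*$; $V$ in $L^\infty_T(L^p+L^\infty)$ for $1\le p<2$.*

*Proof.* Mass, energy and Lemma 2.1 bound $|\psi|$ in $H^1$. Hence $\psi$ is bounded in $L^m$ for $2\le m<\infty$. From $|\eta*J|^2\le(\eta*\rho)(\eta*|\Lambda|^2)$ and (3.3) we get

$$\int\sigma|v|^2+\int\sigma q^2+\int|\mu|\le C. \tag{4.2}$$

So $\|\mu v\|_1\le C$. This proves assertion 3, because the kernel of $\Delta^{-1}\operatorname{div}$ is $O(|x|^{-1})$.

The set $G=\{|\mu|>1\}$ has bounded measure. For $1<p<2$,
$$\|\mu\|_p\le\|\mu\|_1^{1/p}+\|q\sqrt\sigma\|_2\|\sqrt\sigma\|_{L^{2p/(2-p)}(G)}\le C.$$
Also

$$\|\mu\|_2\le \|q\sqrt\sigma\|_2\|\sqrt\sigma\|_\infty\le C(1+\|\psi\|_\infty). \tag{4.3}$$

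On $\mathbb R^2$, the field $A(t)\in L^6$ is the Biot–Savart field of $\eta*\mu$. On $\mathbb T^2$ the same holds up to its mean, which is bounded by assertion 3. The Calderón–Zygmund and Sobolev inequalities give the $L_T^\infty$ bounds in assertion 2. It follows that $\nabla\psi=D\psi-iA\psi$ is bounded in $L^2$.

Now write
$$i\partial_t\psi+\tfrac12\Delta\psi=F:=-iA\cdot\nabla\psi+(\tfrac12|A|^2+V+U)\psi.$$
The bounds so far control $F$ in $L^\infty_T(L^p+L^2)$ for all $p<2$ close to $2$. Thus $F$ is bounded in $L_T^\infty H^{-\beta}$ for every $\beta>0$. This also bounds $\partial_t\psi$.

On an interval $I$ of length at most $1/N$, Duhamel's formula and (4.1) give
$$\|P_N\psi\|_{L^4(I\times X)}\le C\big(\|P_N\psi\|_{L_T^\infty L^2}+N^{-1}\|P_NF\|_{L_T^\infty L^2}\big)\le CN^{-1+\beta}.$$
Summing fourth powers over $O(N)$ intervals gives $\|P_N\psi\|_{L^4_TL^4}\le CN^{-3/4+\beta}$. Summing over $N$ proves assertion 1. In particular $\psi$ is bounded in $L^4_TL^\infty$, and (4.3) completes assertion 2. ∎

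## 5. The limit

Use Lemma 4.1, the Arzelà–Ascoli theorem and a diagonal argument to choose $\varepsilon_n\to0$ such that, for every $T$,

$$\psi_n\to\psi,\quad A_n\to A\quad\text{in }C([0,T];L^m_{loc})\text{ for all }m<\infty. \tag{5.1}$$

Interpolating with the bound in $L^4_TH^{s,4}$, $2/3<s<3/4$, gives

$$\psi_n\to\psi\quad\text{in }L^4_TY_{loc},\text{ hence in }L^4_TL^\infty_{loc}. \tag{5.2}$$

We may also assume that $V_n\to V$ weak-$*$ in $L_T^\infty L^{3/2}_{loc}$, and that $E_n\to E$ weak-$*$ in $L_T^\infty Y^*$. The limits $\psi,A,V$ inherit the bounds of Lemma 4.1, and $\partial_tA=\mathbb PE=E+\nabla V$.

From now on, $D,\rho,\Lambda,J$ and $B=\operatorname{curl}A$ refer to the limit. For every $t$,

- $D_n\psi_n(t)\rightharpoonup D\psi(t)$ in $L^2$;
- $J_n(t)\rightharpoonup J(t)$ and $\mu_n(t)\rightharpoonup B(t)$ in $L^{3/2}$.

Also $\sigma_n\to\rho$ and $U_n\to h(\rho)$ in the topology of (5.1). Each product in the Schrödinger equation has at most one weakly convergent factor. Hence

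$$i\partial_t\psi=-\tfrac12D^2\psi+(V+h(\rho))\psi,\qquad\partial_t\rho+\operatorname{div}J=0. \tag{5.3}$$

The quantities $\rho,J,B$ are continuous in time with values in $\mathcal D'$ and have the prescribed initial values. Mass is conserved because $J\in L_T^\infty L^1$. Since $f(\sigma_n)-f(\varepsilon_n)\ge f(\eta_{\varepsilon_n}*\rho_n)$, lower semicontinuity and Lemma 2.1 give $\mathcal E(t)\le\mathcal E(0)$ for every $t$.

**Lemma 5.1.** *For every $t$, $B(t)=\rho(t)q(t)$ for a function $q(t)$ satisfying (1.4). Moreover $E\in L^\infty_TL^1$, and $E=0$ a.e. on $\{\rho=0\}$.*

*Proof.* Let $a,b$ be bounded, measurable and compactly supported, with $a(x)+b(x)z\le\Phi(z)$ for all $x$ and $z$. By (3.3),
$$\int a\rho(t)+bB(t)=\lim_n\int\sigma_n(t)\big(a+bq_n(t)\big)\le\int\rho_0\Phi(q_0).$$
First take $\Phi(z)=z^2$ and $a=-b^2/4$, with $b$ vanishing outside $\{\rho(t)=0\}$. Since $b$ can be multiplied by any constant, $B(t)=0$ a.e. on this set. Define $q=B/\rho$ where $\rho>0$, and $q=0$ elsewhere. A convex function is the supremum of countably many affine minorants. Taking the supremum over $a,b$ therefore gives (1.4).

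Since $E_n$ is bounded in $L_T^\infty L^1$, its limit $E$ is a measure with $|E|(I\times X)\le C|I|$ for open intervals $I$. For $K>0$,
$$|\mu_nv_n|\le K\,\eta_{\varepsilon_n}*|J_n|+(|q_n|-K)_+\sigma_n|v_n|.$$
By (3.3) and (4.2), the last term has $L^1$ norm at most $C\delta_K$ at every time, where
$$\delta_K^2=\int\rho_0(|q_0|-K)_+^2\longrightarrow0\qquad(K\to\infty).$$
Along a subsequence, $|\Lambda_n|\rightharpoonup\ell$ in $L^2_TL^2$, so $|J_n|\rightharpoonup|\psi|\ell$ in $L^1_{loc}$. Thus, for every Borel set $S\subset(0,T)\times X$,
$$|E|(S)\le K\iint_S|\psi|\ell+CT\delta_K.$$
If $S$ is a null set or $S\subset\{\psi=0\}$, letting $K\to\infty$ gives $|E|(S)=0$. This proves both claims about $E$. ∎

## 6. The Lorentz force

Define the vector-valued distribution

$$\mathcal L_k=\partial_t(\rho A_k)+\partial_j(J_jA_k)-J_j\partial_kA_j-\rho\,\partial_kV, \tag{6.1}$$

and define $\mathcal L^{(n)}$ in the same way from $(\psi_n,A_n,V_n)$. The third term is integrable because $J,\nabla A\in L^4_TL^2$. The product $\rho\,\partial_kV$ means $\zeta\mapsto\int\langle\partial_kV,\rho\zeta\rangle\,dt$. This is well defined because $\rho\in L^2_TY$ and $\nabla V\in L_T^\infty Y^*$. The product $\rho\,\partial_tA$ is defined likewise.

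We write $\Pi=\operatorname{Im}(\bar\psi\nabla\psi)$, so that $J=\Pi+\rho A$.

**Lemma 6.1.** *We have $\mathcal L=\rho E+BJ^\perp$, and likewise for each $n$.*

*Proof.* The field $A^\delta=\eta_\delta*A$ is locally Lipschitz in $(t,x)$. The continuity equation gives
$$\partial_t(\rho A_k^\delta)+\partial_j(J_jA_k^\delta)=\rho\,\partial_tA_k^\delta+J_j\partial_jA_k^\delta.$$
As $\delta\to0$, we have $\partial_tA^\delta\to\partial_tA$ in $L^2_TY^*$ and $\nabla A^\delta\to\nabla A$ in $L^4_TL^2$. So the identity holds for $A$, and
$$\mathcal L_k=\rho(\partial_tA_k-\partial_kV)+J_j(\partial_jA_k-\partial_kA_j)=\rho E_k+B(J^\perp)_k.$$
Since $E(t)\in L^1$, the duality product $\rho E$ is the pointwise product. ∎

**Lemma 6.2.** *$\mathcal L^{(n)}\to\mathcal L$ in distributions.*

*Proof.* The first two terms of (6.1) converge by (5.1) and the weak convergence of $J_n$. The last term converges because, for a test function $\zeta$, (5.2) gives $\zeta\rho_n\to\zeta\rho$ in $L^2_TY$. In the third term, the part $\rho_nA_{n,j}\partial_kA_{n,j}$ converges because $\rho_nA_n\to\rho A$ in $L^2_{loc}$.

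It remains to treat $\Pi_{n,j}\partial_kA_{n,j}$. It has a div–curl structure in the sense of Murat and Tartar. Put $w_n=\psi_n-\psi$. Since $A_n$ is smooth and divergence-free,
$$\iint\zeta\bar\psi_n\partial_j\psi_n\,\partial_kA_{n,j}=\iint\zeta\bar\psi_n\partial_j\psi\,\partial_kA_{n,j}-\iint w_n\,\partial_j(\zeta\bar\psi_n)\,\partial_kA_{n,j}.$$
The last integral tends to zero. Indeed, $w_n\to0$ in $L^4_TL^\infty_{loc}$, and its other two factors are bounded in $L_T^\infty L^2$ and $L^4_TL^2$.

In the first integral on the right, $\zeta\bar\psi_n\partial_j\psi$ converges strongly in $L^4_TL^2$, and $\nabla A_n$ converges weakly there. Its limit is $\iint\zeta\bar\psi\,\partial_j\psi\,\partial_kA_j$. Take imaginary parts. ∎

**Lemma 6.3.** *$\mathcal L=0$.*

*Proof.* In this proof we suppress the index $n$ on the approximate solution. For a test vector field $\zeta$, Lemma 6.1 gives
$$\int\mathcal L^{(n)}\cdot\zeta\,dx=\int\mu\,\big[\eta*(J^\perp\cdot\zeta)-v^\perp\cdot\eta*(\rho\zeta)\big]\,dx.$$
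Since $\zeta$ is Lipschitz,
$$|\eta*(J^\perp\cdot\zeta)-\sigma v^\perp\cdot\zeta|\le C\varepsilon\,\eta*|J|,\qquad|\eta*(\rho\zeta)-\sigma\zeta|\le C\varepsilon(1+\eta*\rho).$$
The two main terms cancel. The remainder is at most
$$C\varepsilon\big(\|\mu\|_2\|J\|_2+\|\mu v\|_1(1+\|\rho\|_\infty)\big)\le C\varepsilon(1+\|\psi\|_\infty^2).$$
Its time integral tends to zero. Apply Lemma 6.2. ∎

**Lemma 6.4.** *The limit satisfies*
$$\partial_tJ_k+\partial_j\operatorname{Re}(\overline{D_j\psi}D_k\psi)+\partial_k\rho^\gamma-\tfrac14\partial_k\Delta\rho=\mathcal L_k.$$

*Proof.* Suppose first that a function $\psi$ is smooth in $x$, Lipschitz in $t$, and solves $i\partial_t\psi+\frac12\Delta\psi=F$. Differentiation gives

$$\partial_t\Pi_k+\partial_j\operatorname{Re}(\partial_j\bar\psi\,\partial_k\psi)-\tfrac14\partial_k\Delta|\psi|^2=\operatorname{Re}(\bar F\partial_k\psi-\bar\psi\,\partial_kF). \tag{6.2}$$

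Tested against a real vector field $\zeta$, the right side equals $\operatorname{Re}\int\langle F,\Gamma\psi\rangle\,dt$, where $\Gamma=2\zeta\cdot\nabla+\operatorname{div}\zeta$.

Apply this to the mollification $\psi^\delta=\eta_\delta*\psi$ of our limit. By (5.3), its source is $\eta_\delta*(F_1+F_2+F_3)$, where
$$F_1=(\tfrac12|A|^2+h(\rho))\psi,\qquad F_2=V\psi,\qquad F_3=-iA\cdot\nabla\psi.$$
The left side of (6.2) converges as $\delta\to0$, because $\psi^\delta\to\psi$ in $L^2_TH^1$. We compute the three limits on the right.

*The term $F_1$.* It belongs to $L_T^\infty L^2$. Using $\rho h(\rho)-f(\rho)=\rho^\gamma$, its contribution tends to
$$\iint(\tfrac12|A|^2+h(\rho))\operatorname{div}(\rho\zeta)=\iint\rho^\gamma\operatorname{div}\zeta-\rho\,\zeta_kA_j\partial_kA_j.$$

*The term $F_2$.* Let $\chi$ be a spatial cutoff equal to $1$ near the support of $\zeta$. Both $\chi V$ and its gradient lie in $L_T^\infty Y^*$, so $\chi V\in L_T^\infty H^{1/3,4/3}$. The Kato–Ponce inequality [12] and Sobolev embedding give
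$$\|ab\|_{H^{1/3,4/3}}\lesssim\|a\|_{H^{1/3,4/3}}\|b\|_\infty+\|a\|_{12/7}\|b\|_{H^{1/3,6}}\lesssim\|a\|_{H^{1/3,4/3}}\|b\|_Y.$$
Also $\Gamma$ maps $Y$ to the dual space $H^{-1/3,4}$. So the contribution of $F_2$ tends to $\operatorname{Re}\int\langle\chi V\psi,\Gamma\psi\rangle\,dt$.

For smooth $b$ we have $\operatorname{Re}\langle\chi Vb,\Gamma b\rangle=-\langle\nabla V,|b|^2\zeta\rangle$. Both sides are continuous in $b\in Y$, so the identity holds for $b=\psi(t)$ for a.e. $t$. Thus $F_2$ contributes $-\rho\,\partial_kV$.

*The term $F_3$.* Write $\eta_\delta*F_3=-iA\cdot\nabla\psi^\delta-iR_\delta$, with the Friedrichs commutator
$$R_\delta(x)=\int\eta_\delta(y)\big(A(x-y)-A(x)\big)\cdot\nabla\psi(x-y)\,dy.$$
We have
$$\|R_\delta\|_1\le\delta\|\nabla A\|_2\|\nabla\psi\|_2,\qquad\|\Gamma\psi^\delta\|_\infty\le C\delta^{-5/6}\|\psi\|_Y.$$
So $R_\delta$ contributes $O(\delta^{1/6})$.

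Put $\Pi^\delta=\operatorname{Im}(\overline{\psi^\delta}\nabla\psi^\delta)$. Inserting $-iA\cdot\nabla\psi^\delta$ in the right side of (6.2), and using $\operatorname{div}A=0$, gives
$$-\partial_j(A_j\Pi_k^\delta)-\Pi_j^\delta\partial_kA_j.$$
We can pass to the limit because $\Pi^\delta\to\Pi$ in $L^4_TL^2$.

Altogether,
$$\partial_t\Pi_k+\partial_j\big[\operatorname{Re}(\partial_j\bar\psi\,\partial_k\psi)+A_j\Pi_k\big]+\partial_k\rho^\gamma-\tfrac14\partial_k\Delta\rho=-J_j\partial_kA_j-\rho\,\partial_kV.$$
Add $\partial_t(\rho A_k)+\partial_j(J_jA_k)$ to both sides. The lemma follows from
$$\operatorname{Re}(\overline{D_j\psi}D_k\psi)=\operatorname{Re}(\partial_j\bar\psi\,\partial_k\psi)+A_j\Pi_k+J_jA_k.\qquad∎$$

**Proof of existence and of conclusions 1 and 2.** Lemmas 6.3, 6.4 and 2.1 give (1.1). Conclusion 1 was proved in Section 5. Lemmas 2.1 and 5.1 give (1.2) and (1.4).

By Lemmas 6.1 and 6.3, $\rho(E+qJ^\perp)=0$. On the vacuum, $J=0$, and $E=0$ by Lemma 5.1. Hence $E=-qJ^\perp$ almost everywhere. The identity $\partial_tB=\operatorname{curl}E$ is now (1.3). ∎

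## 7. Conservation of energy

Assume $q_0\in L^\infty$. Taking $\Phi(z)=(|z|-\|q_0\|_\infty)_+$ in (1.4) gives $|q|\le\|q_0\|_\infty$. Thus $|B|\le C\rho$ and $|E|\le C|J|$. By the Biot–Savart law and $\partial_tA=\mathbb PE=E+\nabla V$,

$$A\in L_T^\infty L^\infty,\qquad E,\ \partial_tA,\ \nabla V\in L^4_TL^2\cap L_T^\infty L^{4/3},\qquad V\in L_T^\infty(L^4+L^\infty).$$

Next, $\|\psi\|_\infty\le C_m\|\psi\|_m^{1-\theta}\|\psi\|_{C_b^{1/6}}^\theta$ with $\theta=12/(m+12)$. Taking $m$ large shows that $\psi\in L_T^kL^\infty$ for every $k<\infty$. Consequently $g:=h(\rho)\psi$ satisfies

$$\|g\|_{H^1}\le C\|\psi\|_\infty^{2\gamma-2}\in L^1(0,T). \tag{7.1}$$

**Kinetic energy.** The operator $\mathcal H(t)=-\frac12D^2$ is nonnegative and self-adjoint with domain $H^2$. For $\lambda>0$ set
$$\psi_\lambda=(1+\lambda\mathcal H)^{-1}\psi,\qquad J_\lambda=\operatorname{Im}(\bar\psi_\lambda D\psi_\lambda),\qquad G=\langle\psi,\psi_\lambda\rangle\in\mathbb R.$$

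For fixed $\lambda$, the function $\psi_\lambda$ is bounded in $H^2$ on $[0,T]$. We have $\psi\in C([0,T];L^2)$, and $\|A(t)-A(s)\|_4\to0$ as $s\to t$. By the resolvent identity, $\psi_\lambda$ is continuous in $L^2$. By interpolation it is continuous in $H^{3/2}\subset H^1\cap L^\infty$.

Self-adjointness gives
$$\begin{aligned}G(t)-G(s)={}&\operatorname{Re}\langle\psi(t)-\psi(s),\psi_\lambda(t)+\psi_\lambda(s)\rangle\\&-\lambda\operatorname{Re}\langle(\mathcal H(t)-\mathcal H(s))\psi_\lambda(t),\psi_\lambda(s)\rangle.\end{aligned}$$
Since $\partial_t\psi\in L_T^\infty H^{-1}$ and $\partial_tA\in L^4_TL^2$, the function $G$ is absolutely continuous, with
$$G'=2\operatorname{Im}\langle\mathcal H\psi+V\psi+g,\psi_\lambda\rangle-\lambda\int\partial_tA\cdot J_\lambda.$$
The pairing $\langle\mathcal H\psi,\psi_\lambda\rangle$ is real. Using $\psi=\psi_\lambda+\lambda\mathcal H\psi_\lambda$, we find
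$$\operatorname{Im}\langle V\psi,\psi_\lambda\rangle=\frac\lambda2\int\nabla V\cdot J_\lambda,\qquad\operatorname{Im}\langle g,\psi_\lambda\rangle=-\frac\lambda2\operatorname{Im}\langle Dg,D\psi_\lambda\rangle.$$
Mass is conserved. Hence $Q_\lambda:=\lambda^{-1}(\|\psi\|_2^2-G)=\langle\psi,\mathcal H\psi_\lambda\rangle$ satisfies

$$Q_\lambda'=\int E\cdot J_\lambda+\operatorname{Im}\langle Dg,D\psi_\lambda\rangle. \tag{7.2}$$

Let $\lambda\to0$. By the spectral theorem, for every $t$ we have $Q_\lambda\to\frac12\|D\psi\|_2^2$, and $\psi_\lambda\to\psi$, $D\psi_\lambda\to D\psi$ in $L^2$. Also $\|D\psi_\lambda\|_2\le\|D\psi\|_2$.

The diamagnetic inequality $|\psi_\lambda|\le(1-\frac\lambda2\Delta)^{-1}|\psi|$ (see [5]) gives $\|\psi_\lambda\|_\infty\le\|\psi\|_\infty$. So $J_\lambda\to J$ in $L^2$ for a.e. $t$. The right side of (7.2) is dominated by the integrable function $C(\|E\|_2\|\psi\|_\infty+\|g\|_{H^1})$. Since $E\cdot J=-qJ^\perp\cdot J=0$, we obtain

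$$\tfrac12\|D\psi(t)\|_2^2-\tfrac12\|D\psi(0)\|_2^2=\int_0^t\operatorname{Im}\langle Dg,D\psi\rangle\,ds. \tag{7.3}$$

**Internal energy.** For $\psi^\delta=\eta_\delta*\psi$,
$$\frac d{dt}\int f(|\psi^\delta|^2)=2\operatorname{Re}\langle\partial_t\psi^\delta,h(|\psi^\delta|^2)\psi^\delta\rangle.$$
For a.e. $t$, the first factor converges to $\partial_t\psi$ strongly in $H^{-1}$. The second converges to $g$ weakly in $H^1$ and obeys the bound (7.1). Dominated convergence and (5.3) give
$$\int f(\rho(t))-\int f(\rho_0)=\int_0^t2\operatorname{Re}\langle\partial_t\psi,g\rangle\,ds=\int_0^t\operatorname{Im}\langle D\psi,Dg\rangle\,ds.$$
Adding (7.3) yields $\mathcal E(t)=\mathcal E(0)$.

**Continuity.** The function $\psi$ is continuous in $L^m$ for $2\le m<\infty$. So $\int f(\rho)$ is continuous in time, and therefore so is $\|D\psi\|_2$. Since $D\psi$ is weakly continuous in $L^2$, it is strongly continuous. As $A\psi$ and $A|\psi|$ are continuous in $L^2$, we get $\psi\in C([0,\infty);H^1)$, and the continuity of the polar factorization gives conclusion 3. Theorem 1 is proved. ∎

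## 8. Proof of Theorem 2

We follow Sections 2–6, with $B\times J$ in place of $BJ^\perp$. The identity $(B\times J)_k=J_j(\partial_jA_k-\partial_kA_j)$ is unchanged. Lemma 2.1 and the reduction of (a) to (b) hold with the same proofs, because $\rho_0q_0\xi\in L^1\cap L^{3/2}$ has its Biot–Savart field in $L^3$. We make the phase $S$ axisymmetric by averaging over rotations.

**Step 1: regularization.** In (3.1), keep $\mu(0)=\eta*(\rho_0q_0)$ and take
$$E=-\eta*(\mu\,\xi\times v),\qquad A(0)=\operatorname{curl}(-\Delta)^{-1}\eta*(\mu(0)\xi).$$
Since $\xi$ is Lipschitz, $\mu(0)\xi\to\rho_0q_0\xi$ in $L^{3/2}$. Hence $A(0)\to A_0$ in $L^3$, and $A(0)\psi_0\to A_0\psi_0$ in $L^2$.

Run the contraction on axisymmetric pairs $(s,j)$; every operation preserves the symmetry. Replace $\|\mu\|_1$ by $\|(1+r)\mu\|_1$, which grows at most linearly when $v$ is bounded. For an axisymmetric vector field $w$,

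$$\operatorname{curl}(\xi\times w)=\xi\operatorname{div}w, \tag{8.1}$$

because $\operatorname{div}\xi=0$ and $\xi\cdot\nabla w=w\cdot\nabla\xi$. Thus $B=\eta*(\mu\xi)$. Energy is conserved because $v\cdot(\xi\times v)=0$. The rest of Proposition 3.1 is unchanged. In particular, $|q|\le\|q_0\|_\infty$ and (4.2) hold.

**Step 2: global bounds.** The density $\sigma q^2$ is transported by $v$. So $Z=\int r^2\sigma q^2$ satisfies
$$Z(0)\le\int r^2\,\eta*(\rho_0q_0^2)\le C,\qquad|Z'|\le2\|q_0\|_\infty Z^{1/2}\Big(\int\sigma|v|^2\Big)^{1/2}.$$
Hence $Z$ is bounded on $[0,T]$ uniformly in $\varepsilon$, and so is $\|E\|_1\le CZ^{1/2}$.

Also $\frac d{dt}\int r|\mu|\le\|\mu v\|_1\le C$. Splitting at $r|\mu|=1$ as in Lemma 4.1 bounds $r\mu$ in $L^{3/2}$. Therefore $A$ is bounded in $L^3$, and $\psi$ is bounded in $H^1$.

**Step 3: local bounds.** In place of the Strichartz estimate we use, for axisymmetric $a\in H^1(\mathbb R^3)$,

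$$\|r^{1/2}a\|_{L^8(\{|x|<R\})}\le C_R\|a\|_{H^1}. \tag{8.2}$$

To prove it, we may take $a$ smooth and supported in $\{|x|<2R\}$. Apply the embedding $H^1\subset L^8$ on the half-plane $(r,x_3)$ to $r^{5/8}a$. This gives
$$\|r^{1/2}a\|_8^2\le C_R\int_{\mathbb R^3}\big(|\nabla a|^2+r^{-7/4}|a|^2\big)\,dx.$$
Since $r^{-7/4}\in L^p_{loc}(\mathbb R^2)$ for some $p>1$, the Hölder and Sobolev inequalities in each horizontal plane bound the last term by $C_R\|a\|_{H^1}^2$.

By (8.2), $r\rho$ is bounded in $L^4_{loc}$ and $rJ$ is bounded in $L^{8/5}_{loc}$. Moreover,
$$|\mu\xi|\le C\big(\eta*(r\rho)+\varepsilon\,\eta*\rho+\varepsilon r\big),\qquad|\mu\,\xi\times v|\le C\big(\eta*(r|J|)+\varepsilon\,\eta*|J|\big).$$
Young's inequality gives
$$\|\eta*\rho\|_4\le C\varepsilon^{-1/4}\|\rho\|_3,\qquad\big\|\eta*|J|\big\|_{8/5}\le C\varepsilon^{-1/8}\|J\|_{3/2}.$$
So $\mu\xi$ and $B$ are bounded in $L^4_{loc}$, while $\mu\,\xi\times v$ and $E$ are bounded in $L^{8/5}_{loc}$.

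The $L^1$ bound on $E$ bounds $V$ in $L^1_{loc}$. Apply interior elliptic estimates to $\operatorname{div}A=0$, $\operatorname{curl}A=B$ and $\Delta V=-\operatorname{div}E$. Uniformly in $\varepsilon$ and $t\le T$, we obtain bounds for
$$A\ \text{ in }W^{1,4}_{loc}\subset L^\infty_{loc},\qquad V\ \text{ in }W^{1,8/5}_{loc}\subset L^3_{loc},\qquad\partial_tA\ \text{ in }L^{8/5}_{loc}.$$
Since $\gamma\le2$, the term $U\psi$ is bounded in $L^2$. Thus $\partial_t\psi$ is bounded in $H^{-1}_{loc}$.

**Step 4: the limit.** Along a subsequence, $A_n\to A$ locally uniformly, $\psi_n\to\psi$ in $C([0,T];L^m_{loc})$ for $m<6$, and $V_n\to V$ weak-$*$ in $L_T^\infty W^{1,8/5}_{loc}$. As in Section 5, we obtain (5.3), the initial values, conservation of mass and the energy inequality.

For each $t$, $\mu_n(t)$ converges weakly in $L^{3/2}_{loc}$ to the function $\mu(t)$ determined by $B(t)=\mu(t)\xi$. The proof of Lemma 5.1 gives $\mu=\rho q$ and (1.4). It also gives $E=0$ on the vacuum, since $|E_n|\le C(1+r)\,\eta*\eta*|J_n|$.

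**Step 5: the Lorentz force.** The proofs of Lemmas 6.1–6.4 apply with the following estimates. All norms are local in space, and all bounds are uniform for $t\le T$.

- *Lemma 6.1.* Pair $\rho\in L^{8/3}$ with $\partial_tA,\nabla V\in L^{8/5}$, and $J\in L^{4/3}$ with $\nabla A\in L^4$. All these products are now ordinary functions.
- *Lemma 6.2.* We have $\rho_n\to\rho$ in $L^{8/3}$, $w_n\to0$ in $L^4$, and $\bar\psi_n\nabla\psi\to\bar\psi\nabla\psi$ in $L^{4/3}$. Also $\nabla\psi_n$ is bounded in $L^2$, and $\nabla A_n\rightharpoonup\nabla A$ in $L^4$.
- *Lemma 6.3.* The main terms $\mu\sigma(\xi\times v)\cdot\zeta$ cancel. The remainder is at most
$$C\varepsilon\big(\|\mu\xi\|_4\|J\|_{4/3}+\|\mu\,\xi\times v\|_{8/5}(1+\|\rho\|_{8/3})\big)\le C\varepsilon.$$
- *Lemma 6.4.* Both $F_1$ and $F_2$ lie in $L^2$, so their contributions converge directly and are identified by integration by parts. We have $\Pi^\delta\to\Pi$ in $L^{4/3}$. Finally, $\|R_\delta\|_{4/3}\le C\delta$ and $\|\Gamma\psi^\delta\|_4\le C\delta^{-3/4}$, so the commutator contributes $O(\delta^{1/4})$.

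Hence $\rho E+B\times J=0$, and (1.1) follows from Lemma 2.1. That lemma also gives $\operatorname{curl}J-2\nabla\sqrt\rho\times\Lambda=\rho^2q\,\xi$. Since $E$ and $J$ vanish on the vacuum, $E=-q\,\xi\times J$ almost everywhere. The identity $\partial_tB=\operatorname{curl}E$ is the asserted vorticity equation. ∎
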